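\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fb}{\mathfrak b}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\med}{\operatorname{med}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Carleman estimates for large critical potentials]{Carleman estimates for large critical potentials\\ and the sharp order of vanishing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B60, 35J10, 42B37}
\keywords{Carleman estimate, quantitative unique continuation, critical potential}

\begin{abstract}
Let $d\ge3$ and $V\in L^{d/2}$. By the theorem of Jerison and Kenig, a nontrivial solution of $|\Delta u|\le|Vu|$ vanishes to finite order at every point. The known bounds for this order by a power of $\|V\|_{L^t}$ require $t>d/2$, and the power blows up as $t\to d/2$. We prove that at the critical exponent the order of vanishing of a normalized solution is at most
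\[ C\Big(1+\int|V|^{d/2}\,dx\Big), \]
and that this linear dependence is optimal. The proof rests on Carleman estimates for $\Delta-V$, with $V$ of arbitrary size, whose weights vanish at $O(\int|V|^{d/2})$ points.
\end{abstract}
\maketitle

\section{Introduction and results}

This note is about the differential inequality
\begin{equation}\label{ineq}
|\Delta u|\le |Vu|
\end{equation}
in dimensions $d\ge3$, where $u$ and $V$ may be complex and the scale invariant quantity
\[ K=\int|V|^{d/2}\,dx \]
is finite. Let $p=\frac{2d}{d+2}$ and $q=\frac{2d}{d-2}$. Unique continuation for \eqref{ineq} follows from the $L^p$--$L^q$ Carleman estimate of Jerison and Kenig \cite{JK} with power weights. Its weak form also follows from the estimate
\begin{equation}\label{krs}
\|e^{v\cdot x}u\|_{L^q}\le C\|e^{v\cdot x}\Delta u\|_{L^p},\qquad v\in\R^d,
\end{equation}
of Kenig, Ruiz and Sogge \cite{KRS}. Jeong, Kwon and Lee \cite{JKL} found all pairs of exponents for which \eqref{krs} is true. No smaller exponent than $d/2$ gives unique continuation \cite{KT2}. In these arguments the potential is absorbed on a set where its norm is small. The size of such a set is not controlled by $K$, so the arguments do not say how fast a solution can vanish.

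For bounded potentials the order of vanishing of a normalized solution is $O(1+\|V\|_\infty^{2/3})$, and the exponent is sharp \cite{BK,Me}. For $V\in L^t$ with $d/2<t<\infty$, bounds by $\|V\|_t^{\mu}$ for the order of vanishing, or for the logarithm of the constant in the three-ball inequality, are due to Davey and Zhu \cite{DZ}, Davey \cite{Da}, Caro, Ervedoza and Thabouti \cite{CET}, and Malinnikova and Zhu \cite{MZ}. When $t\le d$ the last two papers give
\[ \mu=\frac{4dt}{(3d+2)(2t-d)}\qquad\text{and}\qquad \mu=\frac{2dt}{(d+2)(2t-d)} \]
respectively, and both tend to infinity as $t\to d/2$. The quantitative results known to us for $t=d/2$ assume that $V$ is small, or close to a fixed potential \cite{Ch,CT}; see also \cite{MV}. This leaves the question \emph{whether the theorem of Jerison and Kenig has a quantitative form which depends on $V$ only through $K$, and if so, what the correct dependence is.}

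Our main result answers both parts. Write $B_r=B(0,r)$, and let $\med_r(u)$ be the largest $t\ge0$ such that $|u|\ge t$ on at least half of $B_r$.

\begin{thm}\label{main}
Let $d\ge3$, let $u\in H^1(B_4)$ satisfy \eqref{ineq}, and put $K=\int_{B_4}|V|^{d/2}$. Suppose that $\|u\|_{L^2(B_4)}\le e^{N}\med_1(u)$ for some $N\ge0$. Then, for $0<r\le1/2$,
\[
\|u\|_{L^2(B_r)}\ge r^{\Lambda}\|u\|_{L^2(B_4)},\qquad
\med_{2r}(u)\le e^{\Lambda}r^{-d/2}\|u\|_{L^2(B_r)},
\]
where $\Lambda=C(1+K+N)$ and $C$ depends only on $d$.
\end{thm}

At the critical exponent $\med_1(u)$ cannot be replaced by $\|u\|_{L^2(B_1)}$. Indeed, a solution in $L^2(\R^d)$ can be concentrated by scaling at a point with $|x|=3/4$, and this does not change $K$. For global solutions no normalization is needed.

\begin{cor}\label{global}
Let $V\in L^{d/2}(\R^d)$, and let $0\ne u\in\dot H^1(\R^d)$ satisfy \eqref{ineq}. Then, for every $x_0$, all small $r$ and all large $R$,
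\[ \|u\|_{L^2(B(x_0,r))}\ge r^{CK},\qquad \|u\|_{L^2(B_{2R}\setminus B_R)}\ge R^{-CK}. \]
\end{cor}

Thus the quantity which bounds the number of bound states in the Cwikel--Lieb--Rozenblum inequality also bounds the order of every zero of a zero mode, including the one at infinity. For example, a nonzero finite energy solution of $-\Delta u=|u|^{4/(d-2)}u$ vanishes and decays to order at most $C\|\nabla u\|_2^2$. Both results are sharp, even for smooth real potentials.

\begin{prop}\label{sharp}
For every integer $\nu\ge1$ there are a real $V\in C_0^\infty(\R^d)$ with $K\le C\nu$ and a real solution $0\neq u\in\dot H^1$ of $\Delta u=Vu$ which is $O(|x|^\nu)$ at the origin and $O(|x|^{2-d-\nu})$ at infinity. There is also a solution as in Theorem \ref{main}, with $K\le C\nu$ and $N\le C$, which is $O(|x|^\nu)$ at the origin.
\end{prop}

\subsubsection*{Carleman estimates with zeros}
Put $L=\Delta-V$ and $[u]_r=r^{-1}|\nabla u|+r^{-2}|u|$. Let $\cD$ be the space of compactly supported $u\in H^1$ with $Lu\in L^2$. The following is a counterpart of \eqref{krs} for potentials of any size.

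\begin{thm}\label{carl}
For every $V\in L^{d/2}(\R^d)$ there are points $x_1,\dots,x_J$, not necessarily distinct, with $J\le CK$, such that
\[
\Big\|e^{v\cdot x}\prod_{j=1}^J\min\Big(1,\frac{|x-x_j|}{R}\Big)\,[u]_R\Big\|_{L^2}\le e^{C(1+K)}\|e^{v\cdot x}Lu\|_{L^2}
\]
for all $v\in\R^d$, $R>0$, and $u\in\cD$ supported in a ball of radius $R$.
\end{thm}

\subsubsection*{The method}
We regard $V$ as a small potential together with $O(K)$ points at which solutions may have poles, and we let the weight vanish at these points. In the plane, polynomial weights of this kind come from holomorphic functions; compare Donnelly and Fefferman \cite{DF}. In higher dimensions we use that $\log|x-y|$ is subharmonic on every two-plane, that is, $2$-plurisubharmonic in the terminology of Harvey and Lawson \cite{HL}. This property survives addition and implies a weak form of H\"ormander's pseudoconvexity.

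The weight must still be made strictly pseudoconvex, as in Koch and Tataru \cite{KT1}. Doing so at every scale would destroy the linear bound. We spend only a fraction $n^{-c}$ of the weight on a cluster of $n$ points, and these losses are summable over dyadic $n$. Two facts make this possible. First, the Sobolev exponents leave room near the characteristic set: by \cite{JKL}, the singular part of the multiplier in \eqref{krs} is already bounded on the line $\frac1p-\frac1q=\frac2{d+2}$. We use the corresponding gain for power weights. Second, critical points of the weight can be avoided by maximizing over its translates. This is related to Burq's use of two weights \cite{Bu} and to Wolff's selection of a weight adapted to the solution \cite{W}.

Section 2 contains the estimates for small potentials. Section 3 carries out the induction on the number of points and proves Theorem \ref{carl}. The remaining statements are proved in Section 4.

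\subsubsection*{Notations}
The constants $c$, $C$, and those implicit in $\lesssim$, $\sim$, $O(\cdot)$, depend only on $d$. We write $\|\cdot\|$ and $\|\cdot\|_E$ for the norms of $L^2$ and $L^2(E)$, and $tB$ for the concentric dilate of a ball $B$.

\section{Preliminaries: Estimates for small potentials}

For a real $C^2$ function $\Phi$, let $\fs[\Phi]$ be the sum of the two smallest eigenvalues of $\nabla^2\Phi$. It is the least trace of $\nabla^2\Phi$ on a two-plane, so $\fs$ is superadditive. If $\fs[\Phi]\ge0$ then, since $d\ge3$, the largest eigenvalue equals the operator norm of $\nabla^2\Phi$ and lies in $[\Delta\Phi/d,\Delta\Phi]$. For $r\ge0$ let $\fp_r(x)=\frac12\log(r^2+|x|^2)$. Computing the radial and tangential eigenvalues gives
\begin{equation}\label{hess}
\fs[\fp_r]=\frac{2r^2}{(r^2+|x|^2)^2},\qquad
\Delta\fp_r\ge\frac1{r^2+|x|^2},\qquad
\fs[h(\fp_r)]\ge\frac{h''(\fp_r)}{r^2+|x|^2},
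\end{equation}
the last inequality being valid where $0\le h''\le2h'$.

Let $E_j$ be the projection onto spherical harmonics of degree $j$.

\begin{thm}[Sogge \cite{So}]\label{sogge}
$\|E_jf\|_{L^q(\mathbb S^{d-1})}\lesssim(1+j)^{1/q}\|f\|_{L^2(\mathbb S^{d-1})}$.
\end{thm}

We call $\lambda$ \emph{nonresonant} if $\lambda\in\Z+\frac{d+1}2$. In the coordinates $x=e^t\vartheta$,
\[ P_\lambda:=|x|^{\lambda+\frac{d+2}2}\Delta\,|x|^{-\lambda-\frac{d-2}2}=(\partial_t-\lambda)^2+\Delta_\vartheta-\tfrac{(d-2)^2}4 . \]
The next lemma is the inequality of \cite{JK} together with a local gain. The proof follows Jerison \cite{J}.

\begin{lem}\label{green}
Let $\lambda\ge1$ be nonresonant, and let $G=P_\lambda^{-1}$ on $\R\times\mathbb S^{d-1}$. Then
\[ \|G\|_{p\to q}+\lambda\|G\|_{2\to2}+\lambda^{1/2}\big(\|G\|_{2\to q}+\|G\|_{p\to2}\big)\lesssim1. \]
If $\chi$ is the indicator of a $t$-interval of length $R\le1$, then
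\[ \|\chi G\chi\|_{2\to q}+\|\chi G\chi\|_{p\to2}\lesssim\lambda^{-1}(\lambda R)^{\frac12-\frac1d}. \]
\end{lem}

\begin{proof}
Put $\lambda_j=j+\frac{d-2}2$ and $\delta_j=|\lambda-\lambda_j|\ge\frac12$. On the range of $E_j$, $G$ is convolution in $t$ with
\[
g_j(t)=-\frac{e^{\lambda t-\lambda_j|t|}}{2\lambda_j}\quad(\lambda_j>\lambda),\qquad
g_j(t)=1_{t<0}\,\frac{e^{\lambda t}\sinh(\lambda_j|t|)}{\lambda_j}\quad(\lambda_j<\lambda).
\]
Hence $|g_j(t)|\lesssim(\lambda+\lambda_j)^{-1}e^{-\delta_j|t|/2}$, which gives the $L^2$ bound. Next,
\[ \sum_j\lambda_j^{2/q}|g_j(t)|\lesssim\sum_j\delta_j^{-2/d}e^{-\delta_j|t|/2}\lesssim|t|^{-1+2/d}. \]
So the $L^p$--$L^q$ bound follows from Theorem \ref{sogge}, its dual, and fractional integration in $t$. By Theorem \ref{sogge} and the inequalities of Young and Cauchy--Schwarz,
\[
\|\chi G\chi\|_{2\to q}^2\lesssim\sum_j\frac{\lambda_j^{1-2/d}}{(\lambda+\lambda_j)^{2}}\min(R,\delta_j^{-1})^{2-\frac2d}\lesssim\lambda^{-1-\frac2d}R^{1-\frac2d}.
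\]
Without the cutoffs the same computation holds with $R=1$. It applies to the adjoint as well, which gives the $L^p$--$L^2$ bounds.
\end{proof}

We say that $V$ is \emph{small} on $E$ if $\int_E|V|^{d/2}\le\delta$, where $\delta>0$ is a sufficiently small dimensional constant.

\begin{lem}\label{power}
Let $\lambda\ge2$ be nonresonant. If $u\in\cD$, $0\notin\supp u$, and $V$ is small on $\supp u$, then $\||x|^\lambda[u]_{|x|}\|\lesssim\||x|^\lambda Lu\|$.
\end{lem}

\begin{proof}
The function $w=|x|^{\lambda-1+(d-2)/2}u$ solves $P_{\lambda-1}w=|x|^2Vw+f$, where $\|f\|_2=\||x|^\lambda Lu\|$ and the norms of $w,f$ are taken on the cylinder. Lemma \ref{green} and H\"older's inequality give $\|w\|_q\lesssim\lambda^{-1/2}\|f\|_2$, and then $\lambda\|w\|_2\lesssim\|f\|_2$. Pairing the equation with $w$ gives $\|\nabla w\|_2\lesssim\|f\|_2$.
\end{proof}

We next allow a large perturbation of the weight, on a region which may extend over arbitrarily many scales.

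\begin{prop}\label{weak}
Let $\beta=\frac1{4d}$, $0<\rho_1<\rho_2\le4$, and let $D\subset\{\rho_1<|x|<\rho_2\}$ be open. Let $\Phi=\lambda\log|x-a|+\varphi\in C^4(D)$ with $|a|\ge5$, and put $\tau=\lambda/|a|$. Assume that $\tau\rho_1$ exceeds a suitable dimensional constant and that, on $D$,
\[ \fs[\Phi-2\log|x|]\ge0,\qquad |x|^i|\nabla^i\varphi|\le(\tau|x|)^{2\beta}\quad(1\le i\le4). \]
Let $u\in\cD$. If $V$ is small on $\supp u$ and $B(x,|x|/10)\subset D$ for all $x\in\supp u$, then
\[ \|\sigma^{1/2}e^\Phi[u]_{|x|}\|\lesssim\|e^\Phi Lu\|,\qquad \sigma=(\rho_1/|x|)^{1/2}+(|x|/\rho_2)^{1/2}. \]
\end{prop}

\begin{proof}
Let $\sigma_1=\sigma+(\tau|x|)^{-\beta}$. We add to $\Phi$ the bounded function $C_1|x|^2+\sigma_1$, where $C_1$ is large. If $\tau\rho_1$ is large in terms of $C_1$, the bounds on $\varphi$ persist up to a factor $2$. Applying \eqref{hess} to $2\log|x|+\sigma_1$, we now have
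\[ \fs[\Phi]\ge2\Sigma,\qquad \Sigma=2C_1+\tfrac12\beta^2\sigma_1|x|^{-2}. \]
We first show that
\begin{equation}\label{L2}
\|u\|_X:=\|\sigma_1^{1/2}|x|^{-1}e^\Phi(|\nabla u|+\tau|u|)\|\lesssim\|e^\Phi\Delta u\|,\qquad u\in C_0^\infty(D).
\end{equation}
Put $w=e^\Phi u$, $g=\nabla\Phi$, $\mathbf e=g/|g|$ and $\mathcal H=\nabla^2\Phi$, so that $|g|\sim\tau$. We have $e^\Phi\Delta u=P_1w-P_2w$, where $P_1=\Delta+|g|^2$ and $P_2=2g\cdot\nabla+\Delta\Phi$. Integration by parts yields
\[
\|e^\Phi\Delta u\|^2=\|P_1w\|^2+\|P_2w\|^2+\int4\mathcal H(\nabla w,\nabla\bar w)+\big(4\mathcal H(g,g)-\Delta^2\Phi\big)|w|^2 .
\]
Let $\ell=\mathcal H(\mathbf e,\mathbf e)-\Sigma$ and $\mu=\tau+(\tau|x|)^{2\beta}|x|^{-2}$. With constants independent of $C_1$, we have $|\mathcal H|+|\ell|\lesssim\mu$ and $|\Delta\ell|+|\Delta^2\Phi|\lesssim\mu|x|^{-2}\le\mu^2$. Since $\mathcal H+\ell\ge\Sigma$ on $\mathbf e^\perp$,
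\[ \mathcal H(\nabla w,\nabla\bar w)+\ell|\nabla w|^2\ge\Sigma|\nabla w|^2-C\mu\tau^{-1}|\nabla w|\,(|P_2w|+\mu|w|). \]
Moreover, $\mathcal H(g,g)=(\ell+\Sigma)|g|^2$ and
\[ \int\ell|g|^2|w|^2=\int\ell|\nabla w|^2+\ell\operatorname{Re}(\bar wP_1w)-\tfrac12\Delta\ell\,|w|^2 . \]
Absorbing the terms which contain $P_1w$ or $P_2w$, we obtain
\[ \|e^\Phi\Delta u\|^2\ge\int(c\Sigma-C\mu^2\tau^{-2})(|\nabla w|^2+\tau^2|w|^2). \]
As $\mu^2\tau^{-2}\le2+2(\tau|x|)^{4\beta-2}|x|^{-2}$, this proves \eqref{L2}.

Now write $\|f\|_{r,*}=\|(\tau/|x|)^{1/2}e^\Phi f\|_{L^r}$. Consider a ball $Q$ centered near $\supp u$, at distance $\rho$ from the origin, of radius $R=c\rho(\tau\rho)^{-2\beta}$. On $4Q$ the weight $e^\Phi$ is comparable to a constant multiple of $|x-a|^{\lambda'}$, with $\lambda'$ nonresonant and $|\lambda'-\lambda|\le1$. Lemma \ref{green}, in polar coordinates about $a$, provides an inverse $G_0$ of $\Delta$. For $f$ supported in $Q$ and $v=G_0f$ we have, on $2Q$,
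\begin{equation}\label{loc}
\begin{gathered}
\|v\|_{q,*}\lesssim\|f\|_{p,*},\qquad \|v\|_{q,*}\lesssim\eta\,\frac R\rho\,\|e^\Phi f\|,\\
R^{-1}\|e^\Phi(|\nabla v|+\tau|v|)\|\lesssim\eta\|f\|_{p,*},
\end{gathered}
\end{equation}
where $\eta=(\rho/R)^{1/2}(\tau R)^{-1/d}\lesssim(\tau\rho)^{-2\beta}$. The gradient bound comes from the Caccioppoli inequality $\|e^\Phi\nabla v\|_{2Q}^2\lesssim\tau^2\|e^\Phi v\|_{4Q}^2+\|e^\Phi f\|_{L^p}\|e^\Phi v\|_{L^q(Q)}$.

Take a partition of unity $\chi_j$ subordinate to such balls $Q_j$, with the $4Q_j$ of bounded overlap. Take cutoffs $\tilde\chi_j$ supported in $2Q_j$ and equal to $1$ on $Q_j$. Set
\[ u_1=\sum_j\tilde\chi_jG_0(\chi_jVu),\qquad u_2=u-u_1. \]
Then $\Delta u_2=Lu-\sum_j[\Delta,\tilde\chi_j]G_0(\chi_jVu)\in L^2$. By \eqref{loc}, \eqref{L2} and the inclusions $\ell^p\subset\ell^2\subset\ell^q$,
\[ \|u_1\|_X+\|u_1\|_{q,*}+\|e^\Phi\Delta u_2\|+\|u_2\|_X\lesssim\|e^\Phi Lu\|+\|Vu\|_{p,*}. \]
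We also have $\chi_ju_2=G_0\Delta(\chi_ju_2)$ and $\eta\sigma_1^{-1/2}\lesssim1$. So the second bound in \eqref{loc} gives $\|u_2\|_{q,*}\lesssim\|e^\Phi\Delta u_2\|+\|u_2\|_X$. Altogether
\[ \|u\|_X+\|u\|_{q,*}\lesssim\|e^\Phi Lu\|+\delta^{2/d}\|u\|_{q,*}, \]
and the last term is absorbed.
\end{proof}

\section{Estimates for large potentials: Proof of Theorem \ref{carl}}

We begin by choosing the zeros of the weight.

\begin{lem}\label{net}
There is a set $X$ with $\#X\lesssim K$ which has the following property. If $0\le r<R$ and $\{r/2\le|x-z|<2R\}$ contains at most one point of $X$, then $V$ is small on $\mathcal A=\{r\le|x-z|<R\}$.
\end{lem}

\begin{proof}
Choose closed balls $Q_1,Q_2,\dots$ successively. The ball $Q_i$ has the least possible radius $r_i$ subject to $\int_{Q_i\setminus\bigcup_{l<i}Q_l}|V|^{d/2}\ge\delta$. Stop when $V$ is small outside the chosen balls, which takes at most $K/\delta$ steps. For each $i$ put $O(1)$ points into $X$, so that every point of $2Q_i$ is within $r_i/4$ of two of them.

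Suppose that $x\in Q_i\cap\mathcal A$ and $r_i\le R$. Moving $x$ away from $z$, we find $x'\in2Q_i$ with $|x'-z|=\max(|x-z|,r_i)$. The two points of $X$ near $x'$ then violate the hypothesis. So every $Q_i$ which meets $\mathcal A$ has $r_i>R$. If $V$ were not small on $\mathcal A$, some $Q_i$ would meet $\mathcal A$, and the first such ball could be replaced by the smaller ball $\overline B(z,R)$.
\end{proof}

Let $B=B(z,r)$. The \emph{size} of a function $\varphi$ on $B$ is $\max_{1\le i\le4}r^i\sup_{\frac32B}|\nabla^i\varphi|$. A real $F\in C^4(\frac32B)$ is \emph{$n$-admissible} on $B$ if $\fs[F]\ge0$ and
\begin{equation}\label{adm}
F=\lambda\log|x-a|+\varphi,\qquad \lambda\ge0,\quad|a-z|\ge10r,\quad \tau:=\frac{\lambda r}{|a-z|},
\end{equation}
where $\varphi$ has size at most $n+\tau^\beta$. Letting $a\to\infty$, we see that linear functions are $1$-admissible.

The \emph{points} of $B$ are the elements of $Y=X\cap2B$, and we write $k=\#Y$. The \emph{level} of $B$ is the least $i\ge0$ with $k\le2^i$. Given \emph{masses} $m_y\in[A,2A]$, we put
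\[ U_\epsilon(x)=\sum_{y\in Y}m_y\log(|x-y|+\epsilon r) \]
and consider the estimate
\begin{equation}\label{good}
\|e^{F+U_0}[u]_r\|\le e^{E}\|e^{F+U_\epsilon}Lu\|,\qquad u\in\cD,\quad\supp u\subset\overline B .
\end{equation}
We say that $B$, with these masses, is \emph{$\gamma$-good} if \eqref{good} holds with $E=n^{1-\gamma}$ and $\epsilon=n^{-\gamma}$, for every $n\ge n_0+Ak$ and every $n$-admissible $F$. These notions are invariant under translations and dilations.

We fix $\gamma=\beta/50$ and $\gamma'=\gamma/10$, so a $\gamma$-good ball is $\gamma'$-good. Four large dimensional constants $n_0$, $S_0$, $S_1$, $A$ will be chosen in this order, with $A$ an integer. Until Proposition \ref{key} is proved, the implicit constants are independent of these four.

\begin{prop}\label{key}
Every ball, with all masses equal to $2A$, is $\gamma$-good.
\end{prop}

The induction uses up a little of the masses at each level. To keep track of this, let
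\[ \eta_i=A(2^iA)^{-\gamma^2/100},\qquad \alpha_i=A+2(\eta_0+\dots+\eta_{i-1})+\eta_i . \]
Then $\alpha_i+\eta_i=\alpha_{i+1}-\eta_{i+1}$, and $\alpha_i\le2A$ for all $i$ when $A$ is large. The two steps of the induction are as follows.

\begin{lem}\label{improve}
{\rm(a)} Balls without points are $\gamma$-good.

{\rm(b)} Suppose that all balls of level at most $i$ with masses at least $\alpha_i-\eta_i$ are $\gamma'$-good. Then all balls of level $i$ with masses at least $\alpha_i$ are $\gamma$-good.
\end{lem}

\begin{lem}\label{double}
Suppose that, for each $l\le i$, all balls of level $l$ with masses at least $\alpha_l$ are $\gamma$-good. Then all balls of level $i+1$ with masses at least $\alpha_i+\eta_i$ are $\gamma'$-good.
\end{lem}

Both proofs use a localized form of \eqref{good}.

\begin{lem}\label{cut}
Let $\gamma_1\in\{\gamma,\gamma'\}$, and let $n\ge Ak$ exceed a suitable dimensional constant. Put $S=n^{1-\gamma_1/2}$ and $\epsilon=n^{-\gamma_1}$. Suppose that \eqref{good} holds with $E=(2n)^{1-\gamma_1}$ for $F'=F-S|x-z|^2/(4r^2)$ in place of $F$. Then, for all $u\in\cD$,
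\[
\|e^{F+U_0}[u]_r\|_{\frac14B}\le e^{2S}\|e^{F+U_\epsilon}Lu\|_B+e^{-S/50}\|e^{F+U_0}[u]_r\|_B .
\]
The supposition holds if $B$ is $\gamma_1$-good, $n\ge n_0+Ak$, $F$ is $n$-admissible, and $\fs[F]\ge Sr^{-2}$ on $\frac32B$.
\end{lem}

\begin{proof}
In the situation of the last sentence $F'$ is $2n$-admissible, which proves that sentence. Now let $B=B_1$ and
\[ f(t)=\sum_{y\in Y}m_y\log\Big(1+\frac{\epsilon}{|t-|y||}\Big). \]
Then $\int_{1/2}^1f\lesssim n\epsilon\log(2/\epsilon)$, and $f$ is convex between its singularities. Hence $f\lesssim n\epsilon\log(2/\epsilon)$ on some interval $I\subset[\frac12,1]$ of length $\gtrsim1/(k+1)$. For $|x|\in I$ we have $U_\epsilon\le U_0+f(|x|)$.

Apply \eqref{good} for $F'$ to $\chi u$, where $\chi$ is a radial cutoff which drops from $1$ to $0$ on $I$. We have $F'\ge F-S/64$ on $\frac14B$, and $F'\le F-S/16$ for $|x|\in I$. The commutator term therefore carries the factor
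\[ C(k+1)^2\exp\big((2n)^{1-\gamma_1}+Cn\epsilon\log(2/\epsilon)-3S/64\big)\le e^{-S/50}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma \ref{improve}]
We treat (a) and (b) together, with $k\ge1$ in (b). Let $B=B_1$, let $F$ be $n$-admissible as in \eqref{adm}, and let $u\neq0$ be as in \eqref{good}. Note that $\sum m_y\le2n$.

\emph{Step 1. The weights.} Put
\[ r_1=n^{-\frac12+\frac{3\gamma}2},\quad r_2=n^{-\frac14},\quad r_3=n^{-2\gamma},\quad \theta=n^{-\gamma^2/80},\quad \Gamma=n^{1-2\gamma}. \]
Let $\bar\theta=\theta\log(r_3/r_1)$, and let $\pi$ be the probability measure $(1-\bar\theta)\delta_0+\theta1_{[r_1,r_3]}\,dr/r$. Define
\[ \Phi=F+\Gamma|x|^2+\sum_{y\in Y}m_y\int\fp_r(x-y)\,d\pi(r), \]
and let $\Psi$ be the same expression with $\fp_{\max(r,r_2)}$ in place of $\fp_r$. We speak of \emph{Case I} if $\tau<n^{1+5\gamma}$, and of \emph{Case II} otherwise. Put $h_0=c_1\theta r_2$ in Case I, with $c_1$ a small constant, and $h_0=0$ in Case II. For $|h|\le h_0$ let
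\[ \Phi_h=\Phi+\Psi(\cdot+h)-\Psi . \]
Write $Q_z=B(z,r_1)$. Choose $z\in\overline B$ and $|h|\le h_0$ which maximize
\[ \cN=\|e^{\Phi_h}[u]_{r_1}\|_{\frac14Q_z}. \]
Since $\Phi_0\ge F+U_0$, the left side of \eqref{good} is at most $Cr_1^{-d/2}\cN$. We shall apply Lemma \ref{cut} on $Q_z$, with the masses $(1-\bar\theta)m_y$ and with
\[ F_z=\Phi_h-(1-\bar\theta)\sum_{y\in Y\cap2Q_z}m_y\log|x-y| . \]

\emph{Step 2. Derivatives of $F_z$.} With $d_y=|z-y|$, set
\[ \mu=\sum_y\frac{m_yr_3^2}{(r_1+d_y)^2(r_3+d_y)^2},\qquad M=\sum_y\frac{m_y}{(r_2+d_y)^2}. \]
Splitting the sums at $d_y=r_3$ gives
\begin{equation}\label{sums}
M\lesssim\mu+n^{1+4\gamma},\quad \sum_y\frac{m_y}{(r_1+d_y)^2}\lesssim\mu+M,\quad \sum_y\frac{m_y}{(r_2+d_y)^3}\lesssim\frac\mu{r_2}+n^{1+6\gamma}.
\end{equation}
By the last bound, the Hessian of $\Psi(\cdot+h)-\Psi$ on $\frac32Q_z$ is $O(c_1\theta\mu+n^{3/4+6\gamma})$. By \eqref{hess}, the continuous part of $\pi$ contributes $\gtrsim\theta\mu$ to $\fs[F_z]$. So, for small $c_1$,
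\begin{equation}\label{strict}
\fs[F_z]\ge c\theta\mu+\Gamma\quad\text{on }\tfrac32Q_z .
\end{equation}
On $\frac32Q_z$, the contribution of $y$ to $F_z-\Psi(\cdot+h)$ has $j$-th derivatives of order $m_y(r_1+d_y)^{-j}r_2^2(r_2+d_y)^{-2}$. Summing, with the Cauchy--Schwarz inequality when $j=1$, we get
\begin{equation}\label{low}
|\nabla(F_z-\Psi(\cdot+h))|\lesssim r_2\sqrt{\mu M},\qquad
|\nabla^j(F_z-\Psi(\cdot+h))|\lesssim\mu r_1^{2-j}\quad(2\le j\le4).
\end{equation}

In Case I put $H=\Delta\Psi(z)$. Then $\Gamma+M\lesssim H\lesssim n^{1+5\gamma}+M$, and
\begin{equation}\label{psi}
|\nabla^j\Psi|\lesssim Hr_2^{2-j}\quad\text{on }B(z,r_2),\quad2\le j\le4 .
\end{equation}
For $j\ge3$ this holds because $n^{1+5\gamma}r_2\le\Gamma$. The case $j=2$ then follows from $\fs[\Psi]\ge0$. In Case II put $H=n+M$. Here \eqref{sums} and the Cauchy--Schwarz inequality give
\begin{equation}\label{grad}
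|\nabla(F_z-\lambda\log|x-a|)(z)|\lesssim\tau^\beta+\sqrt{n(H+\mu)}.
\end{equation}

In both cases $F_z$ has a decomposition \eqref{adm} on $Q_z$ with parameter $\tau'=r_1|\nabla F_z(z)|$ and with remainder of size
\begin{equation}\label{size}
O\big(r_1^2(H+\mu+\tau^\beta)\big).
\end{equation}
To see this, consider $\psi_g=D|g|\log\big|x-z+Dg/|g|\big|$, whose gradient at $z$ is $g$, and subtract $\psi_g$ with $g=\nabla F_z(z)$ from $F_z$. In Case I take $D$ very large and use \eqref{low} and \eqref{psi}. In Case II take $D=|a-z|$, so that $\lambda\log|x-a|$ is itself of the form $\psi_{g_0}$. The derivatives of $\psi_g$ near $z$ are uniformly Lipschitz in $g$, being homogeneous of degree one and smooth for $g\ne0$. Thus \eqref{size} follows from \eqref{sums} and \eqref{grad}.

\emph{Step 3. Admissibility.} We claim that $F_z$ is $n'$-admissible on $Q_z$, where
\[ n'=C_2\theta^{-2}r_1^2\mu+n^\gamma \]
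and $C_2$ is a large constant. The term with $\tau^\beta$ in \eqref{size} is at most $1$ if $\tau\le n^2$. If $\tau>n^2$, then $\tau'\sim r_1\tau$ by \eqref{grad}, and that term is at most $\frac12\tau'^\beta$. This proves the claim when $\mu\ge c_2\theta^2H$, where $c_2$ is a small constant.

Suppose that $\mu<c_2\theta^2H$. Then $H\lesssim n^{1+5\gamma}$ by \eqref{sums}, so $r_1^2H\lesssim n^{8\gamma}$. Since $\beta/5=10\gamma$, it suffices to prove
\begin{equation}\label{noncrit}
\tau'\ge n^{1/5}.
\end{equation}
In Case II, \eqref{grad} gives $\tau'\sim r_1\tau$, and \eqref{noncrit} follows.

In Case I we use the maximality of $h$. For each $|h'|\le h_0$ there must be $x\in Q_z$ with $\Psi(x+h')\le\Psi(x+h)$. Hence, by \eqref{psi},
\[ \Psi(z+h')-\Psi(z+h)\le CHh_0r_1 . \]
Take an eigenvector for the largest eigenvalue of $\nabla^2\Psi(z)$ whose inner product with $h$ is not positive. Turning it towards $-h$ by an angle of at most $\pi/6$, we get a unit vector $\mathbf e$ with
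\[ \mathbf e\cdot h\le-|h|/2,\qquad \nabla^2\Psi(z)(\mathbf e,\mathbf e)\ge H/(2d). \]
Then $h'=h+h_0\mathbf e$ satisfies $|h'|\le h_0$. Taylor's formula and \eqref{psi} give
\[ \Psi(z+h')-\Psi(z+h)\ge-h_0|\nabla\Psi(z+h)|+Hh_0^2/(8d). \]
As $r_1\ll h_0$, we conclude that $|\nabla\Psi(z+h)|\gtrsim Hh_0$. For small $c_2$ the first bound in \eqref{low} now shows that $\tau'\gtrsim r_1\Gamma h_0\sim\theta n^{1/4-\gamma/2}$. This proves \eqref{noncrit} and the claim.

\emph{Step 4. Conclusion.} Let $S=n'^{\,1-\gamma'/2}$. Since $n'\ge n^\gamma=r_1^2\Gamma$,
\begin{equation}\label{S}
S\le\theta^4n'\le C_2\theta^2r_1^2\mu+r_1^2\Gamma .
\end{equation}
By \eqref{strict}, $\fs[F_z]\ge Sr_1^{-2}$. We check that Lemma \ref{cut} applies on $Q_z$ with $\gamma_1=\gamma'$.

In (b) we have $n\ge2^{i-1}A$, so $\bar\theta m_y\le\eta_i$ and $Q_z$ is $\gamma'$-good with the masses $(1-\bar\theta)m_y$. Also $n'\ge n_0+A\#(Y\cap2Q_z)$.

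In (a) we have $\mu=0$, so \eqref{noncrit} holds, and $V$ is small on $Q_z$. Rescale $Q_z$ to a unit ball centered at distance $2$ from the origin. Proposition \ref{weak}, with $D=\frac32Q_z$ and the weight $F_z'+2\log|x|$, gives \eqref{good} for $F_z'$ with $E=O(1)$.

The last term in Lemma \ref{cut} is at most $Ce^{-S/50}\cN$, and so it is absorbed. Consider the exponent in the remaining term, including $2S$. By \eqref{S} and the choice of $h_0$, each $y$ contributes to it on $Q_z$ at most
\[ m_y\Big(\log(|x-y|+r_3)+\frac{C\theta r_3}{|x-y|+r_3}\Big)\le m_y\log(|x-y|+2r_3). \]
The rest of the exponent is at most $F+C\Gamma$. Thus $\cN\le2e^{C\Gamma}\|e^{F+U_{2r_3}}Lu\|$. This is enough, because $2r_3\le n^{-\gamma}$ and $C\Gamma+C\log n\le n^{1-\gamma}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{double}]
Let $B$ have radius $1$ and level $i+1$. Let $F$ be $n$-admissible as in \eqref{adm}, and let $u$ be as in \eqref{good}. Take a smallest closed ball which contains more than $k/2$ points of $Y$. Move its center to the origin, and let $\rho_0>0$ be its radius and $Y_0$ the part of $Y$ in it. Put
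\[ \rho(x)=(\rho_0^2+|x|^2)^{1/2},\qquad Q_x=B(x,\rho(x)/100). \]
We have $\rho\le5$ on $2B$. For $x\in\overline B$, the ball $2Q_x$ either has radius less than $\rho_0$ or misses $Y_0$. So $Q_x$ has at most $k/2$ points.

\emph{Step 1. The weight.} Put $N=Ak$ if $n\le\tau^\beta$, and $N=n$ otherwise. In both cases $\varphi$ has size at most $N+2\tau^\beta$. Let $T=\tau+N$. Let $W$ consist of $1$ and of the numbers $t=2^j\rho_0\le5$, $j\ge0$, with $\frac12\le Tt\le2N^{2/\beta}$. Then $\#W\lesssim\log N$. With $\kappa=\gamma/4$, $t_y=\rho(y)$ and $\omega(\rho,t)=\min(\rho/t,t/\rho)$, define
\begin{gather*}
e(\rho)=\sum_ym_y\,\omega(\rho,t_y),\qquad b_y=m_y\,e(t_y)^{-\kappa},\\
\fb=\sum_yb_y\delta_{t_y}+N^{1-\kappa}\sum_{t\in W}\delta_t,\qquad
s(\rho)=\int\omega(\rho,t)^{1/2}\,d\fb(t).
\end{gather*}
Let $m_y'=m_y-b_y$. If $n\le\tau^\beta$, subtract in addition $N^{1-\kappa}\#W/\#Y_0$ from $m'_y$ for each $y\in Y_0$. Since $A$ is large, $m_y'\ge m_y-\eta_0\ge A$. Our weight is
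\[ \Phi=F+\sum_ym_y'\log|x-y|+\int2\log\big(\sqrt{\rho(x)}+\sqrt t\,\big)\,d\fb(t)+g(\log\rho(x)), \]
where $g$ is chosen below. By \eqref{hess}, the integral contributes at least $s(\rho)/(8\rho^2)$ to $\fs[\Phi]$.

From $e(t)\le e(\rho)/\omega(\rho,t)$ we get $s\ge e^{1-\kappa}$. In particular $s\ge A^{1-\kappa}$ at every atom of $\fb$. If the points with $t_y\in[t,2t]$ have total mass $\nu$, then $e(t_y)\ge\nu/2$ for each of them. Therefore
\begin{equation}\label{sup}
\fb([t,2t])\lesssim N^{1-\kappa},\qquad s\lesssim N^{1-\kappa}.
\end{equation}
We distinguish three ranges of $\rho\in[\rho_0,5]$:
\[ \text{(i) } T\rho\le1,\qquad \text{(ii) } 1<T\rho<2N^{2/\beta},\qquad \text{(iii) } T\rho\ge2N^{2/\beta}. \]
In (ii) we have $s\gtrsim N^{1-\kappa}$, and in (iii) we have $\tau\rho\ge N^{2/\beta}$.

A \emph{gap} is a component of $\{\rho\in[\rho_0,5]:s(\rho)<S_1\}$. If $\rho$ lies in a gap and $t$ is an atom, then $\omega(\rho,t)^{1/2}\le s(\rho)/s(t)\le S_1A^{\kappa-1}$. Using also $s(t_y)\ge e(t_y)^{1-\kappa}$, we obtain
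\begin{equation}\label{gap}
e(\rho)+\int\omega(\rho,t)\,d\fb(t)\le2S_1^2A^{2\kappa-1}\le1\quad\text{in every gap}.
\end{equation}
There are atoms comparable to $\rho_0$ and to $5$. So a gap is an interval $I=(\rho_1,\rho_2)$ with $\rho_0\ll\rho_1<\rho_2\ll1$ and with $s=S_1$ at both ends. It lies entirely in (i) or entirely in (iii). Between atoms $s$ is a convex function of $\log\rho$, so distinct gaps are separated by an atom and are far apart in $\log\rho$.

We can therefore choose $g$ with $g(\log5)=0$, $-1\le g'\le0$, and derivatives $O(1)$ up to order four, such that on each gap $I$ the number
\[ \lambda_I=\sum_{t_y<\rho_1}m_y'+\fb((0,\rho_1))+g' \]
is constant and nonresonant. Note that $\lambda_I\ge A-1$.

\emph{Step 2. The region $s>S_0$.} Let $x\in\overline B$, and write $\rho=\rho(x)$, $s=s(\rho)$, $r=\rho/100$. Assume $s>S_0$. Let $F_x$ be $\Phi$ without the terms $m_y'\log|\cdot-y|$, $y\in2Q_x$. Then $\fs[F_x]\gtrsim sr^{-2}$ on $\frac32Q_x$. We claim that $F_x$ is $n_x$-admissible on $Q_x$, where
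\[ n_x=C_3s^{1/(1-\kappa)}\ge C_3\max(e(\rho),s) \]
and $C_3$ is a large constant.

In range (i), $F$ and $g(\log\rho)$ have size $O(1)$ on $Q_x$. The other terms have size $O(\omega(\rho,t_y))$ or $O(\omega(\rho,t)^{1/2})$ per unit mass if $t_y>\rho$ or $t>\rho$ respectively. If $|x|\ge\rho/5$, the same bounds hold for the remaining terms after $\log|\cdot|$ is subtracted, and we use \eqref{adm} with pole $0$. If $|x|<\rho/5$, then $\rho\sim\rho_0$ and no subtraction is needed. The remainder thus has size $O(e(\rho)+s)$.

In ranges (ii) and (iii) we keep the term $\lambda\log|\cdot-a|$, whose parameter on $Q_x$ is $\tau_x\ge\frac{10}{11}\tau r$. As $r\le1/20$, the remainder has size at most $CN+2\tau^\beta r\le CN+\frac12\tau_x^\beta$. Now $CN\le n_x$ in (ii), and $CN\le\frac12\tau_x^\beta$ in (iii). The claim follows.

Let $Q_x$ have $k_x$ points and level $l$; then $l\le i$. We have $e(\rho)\gtrsim Ak_x$, so $n_x\ge n_0+Ak_x$. If $y$ is a point of $Q_x$, then $e(t_y)\gtrsim2^lA$ and $k\ge2^l$. It follows that $m_y-m_y'\lesssim A(2^lA)^{-\kappa/2}$, and so
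\[ m_y'\ge\alpha_i+\eta_i-\eta_l\ge\alpha_l . \]
Hence $Q_x$ is $\gamma$-good with the masses $m_y'$. Since $n_x^{1-\gamma/2}\ll s$ for large $S_0$, Lemma \ref{cut} gives
\begin{equation}\label{full}
\|e^\Phi[u]_\rho\|_{\frac14Q_x}\lesssim e^{s}\|e^{\Phi^x}Lu\|_{Q_x}+e^{-\sqrt{S_0}}\|e^\Phi[u]_\rho\|_{Q_x}.
\end{equation}
Here $\Phi^x$ is $\Phi$ with $|\cdot-y|$ replaced by $|\cdot-y|+n_x^{-\gamma}r$ for the points $y$ of $Q_x$.

\emph{Step 3. The gaps.} Let $I=(\rho_1,\rho_2)$ be a gap such that $\mathcal A_I=\{x:\rho(x)\in I\}$ meets $\overline B$. Then $B_{2\rho_2}\subset\frac32B$, and $V$ is small on $\mathcal A_I$ by Lemma \ref{net}. We have
\[ 2\log(\sqrt\rho+\sqrt t)=\log\max(\rho,t)+2\log\big(1+\omega(\rho,t)^{1/2}\big). \]
By \eqref{gap} there is therefore a constant $c_I$ such that
\[ s-C\le\Phi-(F+\lambda_I\log|x|+c_I)\le2s+C\quad\text{on }\mathcal A_I . \]
Suppose that $s\le S_0$ somewhere in $I$. Let $\chi(\rho)$ be a cutoff supported in $I$ and equal to $1$ on $[2\rho_1,\rho_2/2]$. On the rest of $I$ we have $s\ge S_1/2$.

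In range (i), $F$ has bounded oscillation on $\mathcal A_I$, and we apply Lemma \ref{power} to $\chi u$. In range (iii) we apply Proposition \ref{weak} to $\chi u$, with $D=\{\rho_1/2<|x|<2\rho_2\}$ and the weight $F+\lambda_I\log|x|$. This is allowed because
\[ |x|^j|\nabla^j(\varphi+\lambda_I\log|x|)|\lesssim N+\tau^\beta|x|\lesssim(\tau|x|)^\beta. \]
The function $\sigma$ there satisfies $\sigma\gtrsim s/S_1$. Writing $\mathcal U=\min(1,s)^{1/2}e^\Phi[u]_\rho$, we get in both ranges
\begin{equation}\label{empty}
\|\mathcal U\|_{\mathcal A_I\cap\{s\le S_0\}}\lesssim S_1^{1/2}e^{2S_0}\big(\|e^\Phi Lu\|_{\mathcal A_I}+e^{-S_1/2}\|\mathcal U\|_{\mathcal A_I}\big).
\end{equation}

\emph{Step 4. Summation.} Cover $\overline B\cap\{s>S_0\}$ by balls $\frac14Q_x$ such that the $Q_x$ have bounded overlap. Add the squares of \eqref{full} and \eqref{empty}. For $S_0$ and then $S_1$ large, the last terms are absorbed. By \eqref{sup},
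\begin{equation}\label{sum}
\|\mathcal U\|\le e^{Cn^{1-\kappa}}\|e^{\tilde\Phi}Lu\|,
\end{equation}
where at each point $\tilde\Phi$ is $\Phi$ or one of the functions $\Phi^x$.

It remains to compare the weights. Put $\epsilon=n^{-\gamma'}$ and $\mathcal E=n^{1-\kappa}\log^2n$. We claim that on $B$
\begin{equation}\label{compare}
\Phi\ge F+U_0-C\mathcal E,\qquad \tilde\Phi\le F+U_\epsilon+C\mathcal E .
\end{equation}
For the first bound, we have $g\ge0$ and $(\sqrt\rho+\sqrt{t_y})^2\ge|x-y|$. If $n\le\tau^\beta$, the terms from $W$ make up for the mass taken from $Y_0$, since $\rho\ge|x-y|/2$ for $y\in Y_0$. Otherwise every $t\in W$ is at least $n^{-2/\beta}$, so these terms are at least $-C\mathcal E$.

For the second bound there are four contributions.
\begin{itemize}
\item The change from $\Phi$ to $\Phi^x$ costs at most $2Ak_xn_x^{-\gamma}/\epsilon\lesssim n^{1-\gamma+\gamma'}$.
\item The function $2\log(\sqrt\rho+\sqrt{t_y})$ exceeds $\log(|x-y|+\epsilon)$ by $O(1/n)$ if $t_y\le n^{-3}$, because $\rho\le|x-y|+t_y$. For the other $y$ the excess is $O(\log n)$, and by \eqref{sup} their $b_y$ add up to $O(n^{1-\kappa}\log n)$.
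\item The terms from $W$, and the mass taken from $Y_0$, cost $O(\mathcal E)$.
\item We have $g\le\log(5/\rho)$, while one unit of mass at a point of $Y_0$ contributes at most $\log(3\rho)$. Together these cost $O(\log n)$.
\end{itemize}
This proves \eqref{compare}. Finally $1\in W$ gives $s\gtrsim\rho^{1/2}$, so $\mathcal U\gtrsim e^\Phi[u]_1$. Since $\gamma'<\kappa$ and $n\ge A$, \eqref{sum} and \eqref{compare} show that $B$ is $\gamma'$-good.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $B$ be a unit ball with one point $y$, and let $\epsilon=n^{-\gamma'}$. By Lemma \ref{net}, $V$ is small on $B$. Replacing $V$ by $V1_B$ and $X$ by the empty set, we may apply Lemma \ref{improve}(a) to $F+m_y\fp_\epsilon(x-y)$, which is $Cn^{1+4\gamma'}$-admissible. Since $(Cn^{1+4\gamma'})^{1-\gamma}\le n^{1-\gamma'}$, the ball $B$ is $\gamma'$-good.

Thus the hypothesis of Lemma \ref{improve}(b) holds for $i=0$. Applying Lemmas \ref{improve}(b) and \ref{double} alternately, we find that for every $i$ the balls of level $i$ with masses in $[\alpha_i,2A]$ are $\gamma$-good.
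\end{proof}

\begin{proof}[Proof of Theorem \ref{carl}]
List each point of $X$ exactly $2A$ times, and use Proposition \ref{key} with $F=v\cdot x$ and $n=n_0+Ak$. On the right side of \eqref{good}, each factor $|x-y|+\epsilon R$ is at most $4R$.
\end{proof}

\section{The order of vanishing: Proofs of Theorem \ref{main}, Corollary \ref{global} and Proposition \ref{sharp}}

We first show that the linear dependence on $K$ cannot be improved.

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $y_j=(\cos\frac{\pi j}\nu,\sin\frac{\pi j}\nu,0,\dots,0)$ for $0\le j<2\nu$. Fix a smooth positive radial function $\phi$ which equals $|x|^{2-d}$ for $|x|\ge1$. With $\varepsilon=c/\nu$, put
\[ u(x)=\sum_j(-1)^j\varepsilon^{2-d}\phi\Big(\frac{x-y_j}\varepsilon\Big). \]
Let $|x-y_j|\le\varepsilon$. The terms other than the $j$-th form two alternating sums with decreasing terms, so they add up to $O(\nu^{d-2})$. For small $c$ we thus have $|u(x)|\gtrsim\varepsilon^{2-d}$. Hence $V=\Delta u/u$ is smooth, is $O(\varepsilon^{-2})$, and is supported in $2\nu$ balls of radius $\varepsilon$. This gives $K\lesssim\nu$.

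Near the origin, $u$ and its Kelvin transform are harmonic and change sign under the rotation by $\pi/\nu$. No nonzero polynomial of degree less than $\nu$ has this symmetry. This proves the first assertion.

For the second, replace the term $j=0$ by $|x-y_0|^{2-d}$ and form $\tilde u(x)=|x|^{2-d}u(y_0+x/|x|^2)$. This is a smooth bounded solution whose potential has $K\lesssim\nu$. It vanishes to order $\nu$ at $-y_0$ and tends to $1$ at infinity. The function $\tilde u(-y_0+tx)$, with $t$ large, has the required properties.
\end{proof}

For Theorem \ref{main} we need a singular weight.

\begin{prop}\label{radial}
Let $V\in L^{d/2}(\R^d)$. There is a set $X'$ with $\#X'\lesssim K$ such that the following holds for every $\lambda\ge3$. There is a positive function $W$ on $(0,\infty)$ with $W(1)=1$ and
\[ \lambda-1\le-rW'(r)/W(r)\le\lambda+CK, \]
such that, for all $u\in\cD$ with $0\notin\supp u$,
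\[
\|W(|x|)\,\Pi\,u\|\le e^{C(1+K)}\||x|^2W(|x|)Lu\|,\qquad
\Pi(x)=\prod_{y\in X'}\Big(\frac{|x-y|}{|x|+|y|}\Big)^{2A}.
\]
\end{prop}

\begin{proof}
The Kelvin transform preserves $K$, and $|x-y|/(|x|+|y|)$ is unchanged when both points are inverted. So it suffices to prove, with $X'=X\setminus\{0\}$, that
\begin{equation}\label{inv}
\|e^{h(|x|)}\Pi\,[u]_{|x|}\|\le e^{C(1+K)}\|e^{h(|x|)}Lu\|
\end{equation}
for some $h$ with $\lambda-1\le rh'(r)\le\lambda+CK$.

We use the weight $\Phi$ from the proof of Lemma \ref{double} on all of $\R^d\setminus\{0\}$, now with
\[ \rho(x)=|x|,\quad F=\lambda\log|x|,\quad Y=X',\quad m_y=m_y'=2A,\quad \fb=2A\sum_{y\in X'}\delta_{|y|}. \]
Then $e\le s\lesssim K$, and $s\ge2A$ at the atoms, so \eqref{gap} holds. The two extreme gaps extend to $0$ and to $\infty$, where no cutoff is needed. We include $\lambda$ in $\lambda_I$, so that $\lambda_I\ge2$, and choose $g$ as before.

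Steps 2 and 3 of that proof apply at all scales exactly as in range (i), with $F$ counted in the multiple of $\log|x|$. The balls $Q_x$ are $\gamma$-good by Proposition \ref{key}. Only Lemma \ref{power} is used in the gaps, so \eqref{empty} holds without the factor $\min(1,s)^{1/2}$.

The function $h=\Phi-\log\Pi$ is radial and has the stated growth. Moreover $\Phi\le h$, and $\Phi^x\le h+CK$ on $Q_x$. Adding the squares of \eqref{full} and \eqref{empty} gives \eqref{inv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Replacing $V$ by $\Delta u/u$ where $u\ne0$ and by $0$ elsewhere, we may assume that $Lu=0$ in $B_4$. Each of the annuli $\{r/2<|x|<r\}$ and $\{2<|x|<4\}$ contains a shell of relative thickness $\sim1/(1+K)$ on which $V$ is small. By Sobolev's inequality, the Caccioppoli inequality holds in these shells. Cut $u$ off in their middle thirds and apply Proposition \ref{radial}. This gives
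\begin{equation}\label{three}
\|W\Pi u\|_{B_2\setminus B_r}\le e^{C(1+K)}\big(W(r/2)\|u\|_{B_r}+2^{-\lambda}\|u\|_{B_4}\big).
\end{equation}

Let $2r\le t\le1$. The mean of $\log\frac{|x|+|y|}{|x-y|}$ over $B_t$ is bounded uniformly in $y$ and $t$. So the nonnegative function $\log(1/\Pi)$ has mean $O(K)$ there. The subset of $B_t\setminus B_{t/2}$ where $|u|\ge\med_t(u)$ has measure at least $\frac38|B_t|$. Jensen's inequality on this set gives
\[ \|W\Pi u\|_{B_2\setminus B_r}\ge e^{-C(1+K)}W(t)\,t^{d/2}\med_t(u). \]
The case $t=1$ shows that the last term of \eqref{three} can be absorbed if $\lambda$ is a large multiple of $1+K+N$. Hence
\[ t^{d/2}\med_t(u)\le e^{C(1+K)}(2t/r)^{\lambda+CK}\|u\|_{B_r}. \]
The two assertions are the cases $t=1$ and $t=2r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{global}]
We may again assume $Lu=0$. Since $u\ne0$, Sobolev's inequality gives $K\gtrsim1$. Cut $u$ off as above in a shell inside $B_{2R}\setminus B_R$, and apply Theorem \ref{carl} with $v=0$. For large $R$ we obtain
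\[ (2R)^{-J}\Big\|u\prod_j|x-x_j|\Big\|_{B_R}\le e^{C(1+K)}\|u\|_{B_{2R}\setminus B_R}. \]
The norm on the left is positive and increases with $R$, so the second bound follows. The first follows by applying the second to the Kelvin transform of $u$ about $x_0$, which is again an $\dot H^1$ solution, with the same $K$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} J. Bourgain and C. E. Kenig, \emph{On localization in the continuous Anderson--Bernoulli model in higher dimension}, Invent. Math. 161 (2005), 389--426.

\bibitem{Bu} N. Burq, \emph{D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel}, Acta Math. 180 (1998), 1--29.

\bibitem{CET} P. Caro, S. Ervedoza and L. Thabouti, \emph{Quantitative unique continuation for non-regular perturbations of the Laplacian}, arXiv:2411.19021.

\bibitem{Ch} M. Choulli, \emph{Quantitative strong unique continuation for the Schr\"odinger operator with unbounded potential}, arXiv:2309.08651.

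\bibitem{CT} M. Choulli and H. Takase, \emph{Quantitative uniqueness of continuation for the Schr\"odinger equation: explicit dependence on the potential}, arXiv:2504.07533.

\bibitem{Da} B. Davey, \emph{Quantitative unique continuation for Schr\"odinger operators}, arXiv:1903.04021.

\bibitem{DZ} B. Davey and J. Zhu, \emph{Quantitative uniqueness of solutions to second order elliptic equations with singular lower order terms}, arXiv:1702.04742.

\bibitem{DF} H. Donnelly and C. Fefferman, \emph{Nodal sets for eigenfunctions of the Laplacian on surfaces}, J. Amer. Math. Soc. 3 (1990), 333--353.

\bibitem{HL} F. R. Harvey and H. B. Lawson, \emph{$p$-convexity, $p$-plurisubharmonicity and the Levi problem}, arXiv:1111.3895.

\bibitem{JKL} E. Jeong, Y. Kwon and S. Lee, \emph{Carleman estimates and boundedness of associated multiplier operators}, arXiv preprint, 2018.

\bibitem{J} D. Jerison, \emph{Carleman inequalities for the Dirac and Laplace operators and unique continuation}, Adv. Math. 62 (1986), 118--134.

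\bibitem{JK} D. Jerison and C. E. Kenig, \emph{Unique continuation and absence of positive eigenvalues for Schr\"odinger operators}, Ann. of Math. 121 (1985), 463--494.

\bibitem{KRS} C. E. Kenig, A. Ruiz and C. D. Sogge, \emph{Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. 55 (1987), 329--347.

\bibitem{KT1} H. Koch and D. Tataru, \emph{Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients}, Comm. Pure Appl. Math. 54 (2001), 339--360.

\bibitem{KT2} H. Koch and D. Tataru, \emph{Sharp counterexamples in unique continuation for second order elliptic equations}, J. Reine Angew. Math. 542 (2002), 133--146.

\bibitem{MV} E. Malinnikova and S. Vessella, \emph{Quantitative uniqueness for elliptic equations with singular lower order terms}, arXiv:1002.0994.

\bibitem{MZ} E. Malinnikova and J. Zhu, \emph{Doubling inequalities and propagation of smallness for Schr\"odinger equations with singular potentials}, arXiv:2609.12192.

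\bibitem{Me} V. Z. Meshkov, \emph{On the possible rate of decay at infinity of solutions of second order partial differential equations}, Math. USSR Sb. 72 (1992), 343--361.

\bibitem{So} C. D. Sogge, \emph{Oscillatory integrals and spherical harmonics}, Duke Math. J. 53 (1986), 43--65.

\bibitem{W} T. Wolff, \emph{A property of measures in $\R^N$ and an application to unique continuation}, Geom. Funct. Anal. 2 (1992), 225--284.

\end{thebibliography}

\end{document}
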